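# Tree-Width, Courcelle's Theorem, and Graph Minors in Parameterized Logarithmic Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Many proofs of fixed-parameter tractability rest on Bodlaender's algorithm for tree-width, on Courcelle's theorem, or on the minor test of Robertson and Seymour. The first two have logspace versions, but these need space $f(k)\cdot\log n$ and so do not even give fixed-parameter running times. We show that all three problems can be solved deterministically in space $f(k)+O(\log n)$, where the hidden constant does not depend on the parameter $k$. Thus they lie in para-L and can be solved in parallel time $f(k)+O(\log n)$ with FPT work. The same follows for feedback vertex set, path-width, genus, and planar disjoint paths. All results come from one meta-theorem, which combines color coding, short random walks, and catalytic memory to shrink a graph by a factor of $(\log n)^{\Omega(1)}$ at a cost of $O(\log\log n)$ bits.

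## 1 Introduction

A fixed-parameter algorithm runs in time $f(k)\cdot n^{O(1)}$, where $k$ is the parameter and $n$ the input length. Bannach, Stockhusen, and Tantau [4] asked how far such algorithms can be parallelized without exceeding this bound on the total work. Using color coding, they solved problems such as vertex cover and triangle packing in parallel time independent of $n$.

The most general tools of the field cannot be that fast. Computing tree-width [8], model checking monadic second-order (MSO) logic on graphs of small tree-width [16], and minor testing [30] each include the recognition of forests, which is complete for logarithmic space [15]. The smallest class of the hierarchy in [4] that could contain them is therefore para-L, the class of problems solvable in space $f(k)+O(\log n)$. The known algorithms miss this bound because they pay for the parameter in each of logarithmically many stages. The difference matters: a machine with $f(k)\cdot\log n$ bits of memory may run for $n^{f(k)}$ steps, whereas a para-L machine always runs in fixed-parameter time.

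**Our Contributions.** We show that the parameter has to be paid for only once.

**Theorem 1.1.** *Each of the following tasks can be performed deterministically in space $f(k)+O(\log n)$, with $f$ computable and the hidden constant independent of $k$.*

1. *Given a graph $G$ and a number $k$, output a tree decomposition of $G$ of width at most $k$, or report that none exists.*
2. *Given $G$, a number $w$, and an MSO sentence $\varphi$, decide whether $G$ has tree-width at most $w$ and satisfies $\varphi$. Here $k=w+|\varphi|$.*
3. *Given graphs $G$ and $H$, decide whether $H$ is a minor of $G$. Here $k$ is the size of $H$.*

*In particular, each task has circuits of unbounded fan-in, depth $f(k)+O(\log n)$, and size $f(k)\cdot n^{O(1)}$.*

The algorithm repeatedly cuts the graph into clusters of polylogarithmic size and replaces each cluster by a smaller equivalent one. The intermediate graphs are never stored. They are accessed by moving a single pointer, through a recursion of depth $O(\log n/\log\log n)$, and each level of the recursion may keep only $O(\log\log n)$ bits.

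This is too little to hold a vertex name, let alone a cluster. We therefore find the clusters with one fixed list of short walks, so that each member of a cluster is addressed by an index into the list. We process the clusters in a register that all levels share and restore. The parameter affects the shrinking factor and the cost of a level only through terms that are negligible once $n$ is large.

**Related Work.** Elberfeld, Jakoby, and Tantau [18] proved the theorems of Bodlaender and Courcelle for logarithmic space when $w$ and $\varphi$ are fixed. Elberfeld and Kawarabayashi [19] treated graphs of fixed genus. In both cases the constant in front of $\log n$ depends on the parameter.

In the parallel setting, Bodlaender and Hagerup [10] decide tree-width and MSO properties in time $f(k)\log n$ and construct decompositions in time $f(k)\log^2 n$, with linear work. Bannach and Tantau [5] placed Courcelle's theorem in para-NC$^{2+\epsilon}$. Minors can be found sequentially in almost linear time [23], but we know of no published logspace algorithm for an arbitrary fixed $H$. An additive dependence on the parameter has recently been studied for the running time of Courcelle's theorem [22].

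Our proof builds on several earlier ideas:

- Deciding properties by graph reduction goes back to Arnborg et al. [3]. Searching adjacency lists for nearby twins is from [10], and our tree-width argument is protrusion replacement [9].
- The graph minor theory we need is contained in a theorem of Baste, Sau, and Thilikos [6].
- Our clustering is a partition oracle in the sense of Hassidim et al. [21]. Kumar, Seshadhri, and Stolman [25] built such oracles from random walks, and their randomness is studied in [24]. We use a different construction, based on the entropy method for random walks [7] and on min-hashing [12], in order to bound the memory per query.
- The shared register is catalytic memory [13], operated as in the tree evaluation algorithm of Cook and Mertz [14].
- The recursion on a single pointer follows Reingold [29].

**Organization of This Paper.** Section 2 fixes notation and states the meta-theorem. Section 3 develops the tools for its proof, and Section 4 applies it. The main text gives constructions and sketches; complete proofs are in the appendix.

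## 2 Parameterized Space and Compressible Classes

A parameterized problem lies in *para-L* if a deterministic Turing machine with read-only input decides it in space $f(k)+O(\log n)$ for a computable $f$. We use the same name for functions written to an output tape; these are closed under composition. We have para-L $\subseteq$ para-AC$^1$ $\subseteq$ FPT, where para-AC$^1$ denotes circuits of depth $f(k)+O(\log n)$ and size $f(k)\cdot n^{O(1)}$ [4, 20]. Throughout, $O(\cdot)$ hides constants independent of $k$, while $O_k(\cdot)$ hides a computable function of $k$.

The inputs in Theorem 1.1 are simple graphs. Internally, graphs may have loops and parallel edges but no isolated vertices, and $|G|$ is the number of edges. Minors and tree-width refer to the underlying simple graph.

A *piece* is a nonempty graph $P$ with a set $\partial P$ of *boundary* vertices. A *context* for $P$ is a possibly empty graph that shares with $P$ nothing but boundary vertices. For a graph class $\Pi$, pieces $P$ and $Q$ with the same boundary are *$\Pi$-equivalent* if
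$$F\cup P\in\Pi\iff F\cup Q\in\Pi$$
for every context $F$ of both. Every nonempty edge set of a graph $G$ is a *piece of $G$*. Its boundary consists of the vertices incident with an edge in the set and an edge outside it.

**Definition 2.1 (Compressible Families).** Let $(\Pi_k)$ be a family of isomorphism-closed classes of connected graphs such that "$G\in\Pi_k$" is decidable. The family is *compressible* if there are a computable function $c$ and an algorithm with the following properties.

1. No member of $\Pi_k$ has $K_{c(k)}$ as a minor.
2. Given $k$ and any piece $P$, the algorithm uses space $c(k)+|P|^{O(1)}$ and outputs a $\Pi_k$-equivalent piece $\mathrm{red}(P)$ with $|\mathrm{red}(P)|\le|P|$.
3. If $P$ is a piece of a member of $\Pi_k$, then $|\mathrm{red}(P)|\le c(k)\cdot(|\partial P|+1)$.

**Theorem 2.2.** *For every compressible family, deciding whether $G\in\Pi_k$ is in para-L.*

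We need two classical properties of graphs that exclude a minor.

**Fact 2.3** ([27], [2]). *From $q$ one can compute numbers $d\ge2$ and $\gamma$ with the following properties. Every simple $K_q$-minor-free graph is $d$-degenerate. For $0<\varepsilon\le1$, every $K_q$-minor-free graph with $m$ edges has a set of at most $\varepsilon m$ vertices whose removal leaves components with at most $\gamma/\varepsilon^2$ vertices.*

For $S\subseteq V(G)$, an *$S$-bridge* is either a single edge with both ends in $S$ or the set of all edges incident with one component of $G-S$. Its vertices in $S$ are its *attachments*; the others are *inner* vertices. The $S$-bridges partition the edges. Counting arguments like the following are standard in kernelization.

**Lemma 2.4.** *Let $G$ be $K_q$-minor-free and $S\subseteq V(G)$.*

1. *The $S$-bridges with at least $2d$ attachments have at most $2d|S|$ attachments in total, counted with multiplicity.*
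2. *Every nonempty set that is the attachment set of an $S$-bridge can be assigned to one of its elements, its* owner, *so that no vertex owns more than $d+2^d$ sets.*

## 3 Technical Tools

Fix a compressible family, a parameter $k$, and an input length $n$. Take $d$ from Fact 2.3 for $q=c(k)$ and put
$$a=2d\cdot c(k),\quad W=\lceil(\log n)^\delta\rceil,\quad D=W^2,\quad T=D^9,\quad s=D^{40},\quad M=D^{49}.$$
Below we meet finitely many bounds of the form $D^{O(1)}$, with exponents independent of $k$ and $\delta$. We choose the constant $\delta>0$ so small that all of them are at most $\log n$.

Inputs shorter than a computable bound $n_0(k)$ are decided by brute force. We may thus assume that $n$ is large and that each of the finitely many quantities $O_k(1)$ below is at most $\log W$.

Edges are named by numbers below $n$. An edge $e$ has two *darts*, $2e$ and $2e+1$, one at each end. The darts at each vertex are arranged in an arbitrary cyclic order. We use the following permutations of the darts:

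- $\alpha$ exchanges the two darts of each edge.
- $\sigma$ maps a dart to its successor at the same vertex.
- $\tau_j$ agrees with $\sigma$ at vertices of degree at most $j$ and fixes all other darts.

For a word $u$ in these letters and their inverses, $xu$ is the dart reached from $x$ by applying the letters in order.

A *step* assigns to every edge a dart, its *center*. Edges with the same center form a *cluster*. The step replaces every cluster $P$, viewed as a piece, by $\mathrm{red}(P)$. Performing the replacements one at a time shows the following:

> (∗) For any choice of centers, a step preserves membership and non-membership in $\Pi_k$, and it does not increase the number of edges.

### 3.1 Color Coding with Short Seeds

To break symmetry we color numbers as *marked* or *unmarked*. The colorings use the kind of modular hashing that underlies the coloring families of [4]. We need pairwise independence in place of universality.

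**Lemma 3.1.** *For every* density *$\theta\in[1/M,1]$ there is a distribution on markings of $\{0,\dots,n^2-1\}$ with the following properties.*

1. *A marking is described by $O(\log\log n)$ bits and can be evaluated in space $O(\log n)$.*
2. *Each number is marked with probability at most $2\theta$.*
3. *A set $A$ with $1\le|A|\le M$ has no marked element with probability at most $1/(\theta|A|)+1/M$.*

### 3.2 Clustering by Short Walks

The *walk step* is specified by a list $\Omega$ of $M$ words of length $T$ over the letters $\{\mathrm{id},\alpha,\tau_D,\tau_D^{-1}\}$, a number $t<T$, and a marking of density $D^2/M$.

Let $u_1,\dots,u_M$ be the prefixes of length $t$ of the words in $\Omega$. For a dart $x$, define
$$A_x=\bigl\{(y,i) : 1\le i\le|\{j: xu_j=y\}|\bigr\}.$$
This set has $M$ elements, which we code as numbers below $n^2$. Let $z(x)$ be the first component of the least marked element of $A_x$, and let $z(x)=x$ if there is none. The center of an edge $e$ is $z(2e)$.

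**Lemma 3.2.** *There is a list $\Omega$, depending only on $n$, with the following property. For every $G\in\Pi_k$ with $m$ edges, some $t$ and some marking make the walk step produce a graph $G'$ with a set $Z'$ of at most $2m/D$ vertices such that all but $O_k(m/D)$ edges of $G'$ lie in $Z'$-bridges with at most $a$ edges.*

*Sketch of Proof.* Small separators trap a random walk in a set of size $s$, so its entropy after $T$ moves is $O(\log s)$. Some move therefore adds almost no entropy, which forces walks from neighboring darts to have almost the same distribution. Neighboring darts then usually choose the same center, and the clusters have small boundaries. ∎

### 3.3 Clustering Twins

The walk step cannot shrink a graph like $K_{2,n}$, in which many small bridges hang from the same vertices of high degree. A second step deals with these.

Let $Y$ be the set of vertices of degree greater than $W$. Call a $Y$-bridge *small* if it has at most $a$ edges. Small $Y$-bridges $B$ and $B'$ are *partners* if $B=B'$, or if they have the same attachments and $x\sigma^i$ belongs to $B'$ for some dart $x$ of $B$ at an attachment and some $|i|\le W$.

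The *twin step* is specified by a marking of density $W^{-1/2}$. A small $Y$-bridge is a *leader* if its least dart is marked. The edges of a small $Y$-bridge $B$ take as their center the least dart of any leader among the partners of $B$. If there is no such leader, they take the least dart of $B$. Every other edge $e$ has center $2e$.

**Lemma 3.3.** *Let $G'\in\Pi_k$ have at most $m$ edges and a set $Z'$ as in Lemma 3.2. For some marking, the twin step produces a graph with at most $\max\{a,\,m/W^{1/3}\}$ edges.*

### 3.4 Composing Many Steps in Little Space

Our machine has five storage areas:

- a *pointer*, which holds one dart;
- an *advice string*, which specifies the steps;
- a *scratch area* of $O(\log n)$ bits, whose content is never needed across a procedure call;
- a *register* $\rho\in\mathbb F^N$, where $N=D^{O(1)}$ and $\mathbb F$ is a prime field with $N+2\le|\mathbb F|\le 2N+4$;
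- a *stack*.

A procedure is *tidy* if, for every initial content of $\rho$, it terminates and restores $\rho$, and its answer and final pointer do not depend on that content. The next lemma is the interpolation idea of Cook and Mertz [14].

**Lemma 3.4.** *Suppose that each bit of $x\in\{0,1\}^N$ can be obtained by a tidy procedure that restores the pointer and uses at most $\ell$ bits of stack. Let $g\colon\{0,1\}^N\to\{0,1\}$ be computable in the scratch area. Then $g(x)$ can be obtained by such a procedure with $\ell+O(\log\log n)$ bits of stack.*

Vertices have names of $O(\log n)$ bits. A graph is *accessible with cost $\ell$* if it has the following tidy procedures, each using at most $\ell$ bits of stack:

- $\mathsf{Next}$ and $\mathsf{Prev}$ apply $\sigma$ and $\sigma^{-1}$ to the pointer.
- $\mathsf{Name}(i)$ returns bit $i$ of the name of the vertex at the pointer.
- $\mathsf{Alive}$ tells whether the number in the pointer is a dart of the graph.

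**Lemma 3.5.** *If $G$ is accessible with cost $\ell$, then the result of any walk step or twin step specified by the advice is accessible with cost $\ell+O(\log\log n)$.*

Theorem 2.2 follows by alternating the two steps $O(\log n/\log\log n)$ times. The advice then has $O(\log n)$ bits, so the machine can try all possibilities.

## 4 Parameterized Logspace Algorithms for Natural Problems

**Model Checking.** Our MSO formulas may quantify over vertices, edges, and sets of these. They may also refer to labels on the vertices and edges.

**Problem 4.1** ($p_{w,\varphi}$-MC(MSO)).
*Instance:* A labeled graph $G$, a number $w$, and an MSO sentence $\varphi$.
*Parameter:* $w+|\varphi|$.
*Question:* Does $G$ have tree-width at most $w$ and satisfy $\varphi$?

**Theorem 4.2.** *$p_{w,\varphi}$-MC(MSO) $\in$ para-L.*

*Sketch of Proof.* Let $\mathrm{red}(P)$ be a smallest piece with the same MSO type as $P$. A piece of small tree-width with $b$ boundary vertices splits into $O(b+1)$ pieces with small boundaries, and each of these has an equivalent of bounded size. ∎

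**Solutions and Tree Decompositions.** The steps can also be undone within the same space, which turns a solution for the last graph into one for the input.

**Theorem 4.3.** *Given a graph $G$ of tree-width at most $w$ and an MSO formula $\varphi(U_1,\dots,U_j)$, sets satisfying $\varphi$ in $G$ can be computed in para-L whenever they exist. The parameter is $w+|\varphi|$.*

Bojańczyk and Pilipczuk [11] showed that optimal tree decompositions can be defined in MSO logic from suitably chosen sets. This gives the constructive form of Bodlaender's theorem.

**Theorem 4.4.** *Given $G$ and the parameter $w$, one can in para-L output a tree decomposition of width at most $w$ or report that none exists.*

**Graph Minors.**

**Problem 4.5** ($p_H$-MINOR).
*Instance:* Graphs $G$ and $H$.
*Parameter:* The size of $H$.
*Question:* Is $H$ a minor of $G$?

We use the following theorem. Consider simple graphs with $b\ge1$ numbered boundary vertices, allowing isolated vertices. Two such graphs are *compatible* if they induce the same numbered graph on the boundary. Compatible graphs are *$h$-equivalent* if gluing any compatible graph to them along the boundary yields two graphs that have the same minors with at most $h$ vertices and at most $h$ edges.

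**Fact 4.6** (Baste, Sau, and Thilikos [6, Theorem 31 of the arXiv version]; see [31] for computability). *There is a computable function $g$ such that a $K_q$-minor-free graph with the fewest vertices in its $h$-equivalence class has at most $g(q,h)\cdot b$ vertices.*

**Theorem 4.7.** *$p_H$-MINOR $\in$ para-L.*

Theorems 4.2, 4.4, and 4.7 together prove Theorem 1.1. Many concrete problems follow.

**Corollary 4.8.** *The following problems are in para-L.*

1. *Feedback vertex set, parameterized by the size of the solution.*
2. *Finding out whether there is a cycle of length at least $k$.*
3. *Path-width, genus, and vertex deletion to planarity, each parameterized by its value.*
4. *The $k$ disjoint paths problem on $K_q$-minor-free graphs, parameterized by $k+q$.*

## 5 Conclusion

Tree-width, Courcelle's theorem, and minor testing all fit into parameterized logarithmic space. Since each has an L-hard slice, none lies in the class para-AC$^{0\uparrow}$ of [4], and the term $O(\log n)$ in the space bound cannot be removed. Our bounds are theoretical: the function $f$ is enormous, and the exponent of the polynomial work is large.

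Two questions remain. Can parallel time $f(k)+O(\log n)$ be achieved with linear work? And is the disjoint paths problem in para-L on all graphs? Our method needs small separators, so the second question requires a way to shrink graphs with large clique minors.

## A Technical Appendix: Proofs

Each proof is preceded by a short reminder of its claim.

**Claim of Lemma 2.4.** *Bridges with many attachments have few attachments in total, and attachment sets can be spread evenly over owners.*

*Proof.* (1) Each of the $j$ bridges in question has inner vertices. Contract them to one vertex per bridge. This gives a simple bipartite minor whose number $e$ of edges is the quantity to be bounded. From $2dj\le e\le d(|S|+j)$ we get $e\le2d|S|$.

(2) Choose one bridge for each attachment set. Go through these bridges while building a simple graph $\Gamma$ on $S$, initially without edges. If the current attachment set is not yet a clique of $\Gamma$, add one missing edge and associate the set with it.

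The added edges correspond to paths through distinct bridges, so $\Gamma$ is a minor of $G$. Order $S$ so that every vertex has at most $d$ later neighbors in $\Gamma$. A set associated with an edge is owned by the earlier end of that edge. Every other set is a clique and is owned by its earliest vertex. A vertex owns at most $d$ sets of the first kind and $2^d$ of the second. ∎

**Claim of Lemma 3.1.** *There are markings with short descriptions that hit every sufficiently large set with good probability.*

*Proof.* Choose $p$ uniformly among the first $\lceil2M^3\log n\rceil$ primes greater than $M$. Choose $\beta,\beta'\in\{0,\dots,p-1\}$ uniformly, and mark $y$ if
$$(\beta y+\beta')\bmod p<\lceil\theta p\rceil.$$
Since $p=(\log n)^{O(1)}$, the description has $O(\log\log n)$ bits. For each $p$, a number is marked with probability between $\theta$ and $2\theta$.

A nonzero difference of two elements of $A$ has at most $2\log n$ prime divisors. So, with probability at least $1-1/M$, the elements of $A$ are distinct modulo $p$. Their marks are then pairwise independent. By Chebyshev's inequality, none is marked with probability at most $1/(\theta|A|)$. ∎

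**Claim of Lemma 3.2.** *After a suitable walk step, all but $O_k(m/D)$ edges lie in bridges with at most $a$ edges, relative to a set of at most $2m/D$ vertices.*

*Proof.* Write $\tau=\tau_D$. Let $Z$ be the set of vertices of degree greater than $D$, so $|Z|\le2m/D$. The orbits of the group generated by $\alpha$ and $\tau$ are the dart sets of the $Z$-bridges.

Let $X_0$ be a uniformly random dart, and obtain $X_{i+1}$ from $X_i$ by a uniformly random letter from $\{\mathrm{id},\alpha,\tau,\tau^{-1}\}$. The letters are permutations, so every $X_i$ is uniform. Let $p^t_x$ be the distribution of $X_t$ given $X_0=x$, and let $\Delta$ denote total variation distance.

*Trapping the walk.* Apply Fact 2.3 with $\varepsilon=D^{-19}$ to obtain a set $S_0$. Partition the darts according to the $(S_0\cup Z)$-bridges. Each part has $O_k(D^{39})\le s$ darts.

A letter can move a dart out of its part only if the dart is at a vertex of $S_0\setminus Z$. There are at most $D\varepsilon m$ such darts. Let $\lambda_x$ be the probability that the walk from $x$ leaves its part within $T$ moves. The average of $\lambda_x$ is then at most $TD\varepsilon=1/T$.

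*Entropy.* Let $h_t$ be the conditional entropy $\mathrm H(X_t\mid X_0)$ in bits. Given $X_0$, the dart $X_T$ has at most $s$ possible values if the walk stays in its part, and at most $4^T$ in any case. Hence
$$h_T\le1+\log s+\tfrac1T\cdot2T\le D.$$
As $h_0=0$, there is a $t<T$ with $h_{t+1}-h_t\le D^{-8}$. Fix this $t$. By the Markov property and stationarity, $\mathrm H(X_{t+1}\mid X_0,X_1)=h_t$. Therefore
$$h_{t+1}-h_t=\mathrm I(X_1;X_{t+1}\mid X_0)=\mathbb E\,\mathrm{KL}\bigl(p^t_{X_1}\,\big\|\,p^{t+1}_{X_0}\bigr).$$
Pinsker's and Jensen's inequalities give $\mathbb E\,\Delta(p^t_{X_1},p^{t+1}_{X_0})\le D^{-4}$. The first letter equals $\mathrm{id}$ with probability $1/4$, and likewise $\alpha$ and $\tau$. By the triangle inequality,
$$\operatorname{avg}_x\Delta(p^t_x,p^t_{xg})\le4D^{-4}\qquad\text{for }g\in\{\alpha,\tau\}.\tag{1}$$

*The list $\Omega$.* A *test* consists of a set of at most $s$ points, one partial map on this set for each letter, a start point, a set of target points, and a length below $T$. A word *passes* the test if its prefix of that length can be followed from the start and ends in a target. Up to renaming points, there are $2^{O(s\log s)}$ tests.

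Choose the $M$ words independently and uniformly. By Hoeffding's inequality, the fraction that passes a given test is more than $D^{-4}$ below its expectation with probability at most $\exp(-2D^{41})$. So some list $\Omega$ has no such deviation for any test. It depends only on $n$.

Let $\hat p_x$ be the distribution of $xu_j$ for uniform $j$. Use the part of $x$ as a test. For every set $B$ of darts this gives $\hat p_x(B)\ge p^t_x(B)-\lambda_x-D^{-4}$. Thus $\Delta(\hat p_x,p^t_x)\le\lambda_x+D^{-4}$, and (1) yields
$$\operatorname{avg}_x\Delta(\hat p_x,\hat p_{xg})\le8D^{-4}\qquad\text{for }g\in\{\alpha,\tau\}.\tag{2}$$

*The centers.* We have $z(x)=z(xg)$ if $A_x$ has a marked element and the symmetric difference of $A_x$ and $A_{xg}$ has none. This difference has $2M\Delta(\hat p_x,\hat p_{xg})$ elements. By Lemma 3.1,
$$\Pr[z(x)\ne z(xg)]\le D^{-2}+M^{-1}+4D^2\,\Delta(\hat p_x,\hat p_{xg}).$$
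By (2), there is a marking for which only $O(m/D^2)$ darts $x$ violate $z(x)=z(x\alpha)=z(x\tau)$. Fix such a marking.

Let $S$ consist of $Z$ and all vertices incident with more than one cluster. Every vertex of $S\setminus Z$ has a violating dart, so $|S\setminus Z|=O(m/D^2)$. Each $S$-bridge lies in a single cluster, and the boundary of each cluster lies in $S$. Each cluster lies in a single $Z$-bridge, since $z(x)$ is in the orbit of $x$.

*Counting.* Call a cluster *plain* if it is a whole $Z$-bridge with fewer than $2d$ attachments. Consider an $S$-bridge with fewer than $2d$ attachments inside a cluster that is not plain. It has an attachment in $S\setminus Z$, for otherwise it would be a $Z$-bridge and hence equal to its cluster. So there are at most $D|S\setminus Z|$ such bridges.

Every boundary vertex of a cluster is an attachment of an $S$-bridge inside it. With Lemma 2.4(1) we get
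$$\sum_{P\text{ not plain}}(|\partial P|+1)\le4d|S|+2dD|S\setminus Z|=O_k(m/D).$$
The clusters that are not plain are therefore replaced by $O_k(m/D)$ edges in total. A plain cluster is replaced by at most $2d\cdot c(k)=a$ edges, which meet the rest of the graph only in $Z$. Take for $Z'$ the vertices of $Z$ that remain in $G'$. ∎

**Claim of Lemma 3.3.** *A suitable twin step then leaves at most $\max\{a,m/W^{1/3}\}$ edges.*

*Proof.* By (∗) we may assume $|G'|>a$. As $G'$ is connected, every $Z'$-bridge with at most $a$ edges then has an attachment.

Every cluster is a single edge or a union of small $Y$-bridges with the same attachments. It has at most $2a$ boundary vertices and is replaced by $O_k(1)$ edges. So it suffices to show that the expected number of clusters is $O_k(m/\sqrt W)$.

Call a $Z'$-bridge *regular* if it has at most $a$ edges and all its attachments lie in $Y$. Its inner vertices have degree at most $2a\le W$, so it is a small $Y$-bridge. At most $W|Z'|\le2m/W$ of the $Z'$-bridges have an attachment outside $Y$. Thus only $O_k(m/W)$ edges lie outside regular bridges, and at most that many clusters contain such an edge.

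Each remaining cluster either has its center in a leader or is a single regular bridge with no leader among its partners. The expected number of leaders is at most $2m/\sqrt W$.

To count the clusters of the second kind, apply Lemma 2.4(2) to $Z'$. For every regular bridge, choose one of its darts at the owner of its attachment set. Cut the cyclic orders at the vertices of $Z'$ into windows of at most $W$ consecutive darts, using at most $|Z'|+2m/W=O(m/W)$ windows. Group the regular bridges by their attachment set and the window of their chosen dart.

There are $O_k(m/W)$ groups. Each has at most $W$ members, and these are partners of one another. A group with $j$ members has no leader with probability at most $\sqrt W/j+1/M$. It thus contributes at most $\sqrt W+1$ clusters of the second kind in expectation. The total is $O_k(m/\sqrt W)$. ∎

**Claim of Lemma 3.4.** *A function of $N$ bits can be evaluated with $O(\log\log n)$ additional bits of stack.*

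*Proof.* Let
$$\hat g(v)=\sum_{y\in\{0,1\}^N}g(y)\prod_{i=1}^N\bigl(y_iv_i+(1-y_i)(1-v_i)\bigr).$$
This polynomial over $\mathbb F$ agrees with $g$ on $\{0,1\}^N$, and $\hat g(\rho)$ can be computed in the scratch area.

For fixed $\rho$, the polynomial $\omega\mapsto\hat g(\omega\rho+x)$ has degree at most $|\mathbb F|-2$ and constant term $g(x)$. The sum of $\omega^j$ over all $\omega\ne0$ is $-1$ for $j=0$ and is $0$ for $1\le j\le|\mathbb F|-2$. Hence
$$g(x)=-\sum_{\omega\ne0}\hat g(\omega\rho+x).$$
For each $\omega\ne0$, the procedure does the following:

1. It multiplies $\rho$ by $\omega$ and adds $x$ to it, one coordinate at a time.
2. It subtracts $\hat g(\rho)$ from an accumulator.
3. It subtracts $x$ from $\rho$ and divides by $\omega$.

The calls that supply the bits of $x$ are tidy, so they work correctly on the altered register and leave it unchanged. The stack holds only $\omega$, a coordinate index, and the accumulator. ∎

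**Claim of Lemma 3.5.** *A step increases the access cost by $O(\log\log n)$.*

*Proof.* We build the new procedures from those for $G$ in a constant number of layers. Each layer keeps a constant number of variables of $O(\log\log n)$ bits on the stack. These include the number of the step, which locates its advice.

*Addresses.* The letter $\alpha$ flips the last bit of the pointer. To apply $\tau_j^{\pm1}$ to a dart $x$, where $j\le D$, we first test whether $x\sigma^i=x$ for some $1\le i\le j$. For each $i$ and each bit position, we read that bit of the pointer, call $\mathsf{Next}$ $i$ times, read the bit again, and call $\mathsf{Prev}$ $i$ times.

An *address* is a word of length $D^{O(1)}$ with a description of $O(\log\log n)$ bits from which its letters can be computed in the scratch area. We follow an address with a position counter and return by following its inverse. We can therefore evaluate a mark at any address. We can also compare, bit by bit, the darts at two addresses or the names of their vertices.

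*Centers.* In both steps, the center of $e$ is $(2e)u$ for some $u$ in a fixed set $\mathcal A$ of $D^{O(1)}$ addresses, and we can find such a $u$.

In the walk step, $\mathcal A$ consists of the empty word and $u_1,\dots,u_M$. The elements of $A_x$ are the pairs $(xu_j,i_j)$, where $i_j$ counts the $j'\le j$ with $xu_{j'}=xu_j$. Loops over indices find the least marked pair.

In the twin step, $\mathcal A$ consists of the words $u\sigma^iu'$ with $|i|\le W$, where $u,u'$ are words of length at most $2a\le2\log W$ over $\{\alpha,\tau_W\}$. The $Y$-bridge of a dart is small exactly if such words $u$ reach at most $2a$ darts from it, and in that case they reach the whole bridge. So smallness, equality of attachment sets, and the least dart of a leader among the partners are all found by loops over addresses.

*Clusters.* Every dart of the cluster $P$ with center $z$ has the form $zu^{-1}$ or $zu^{-1}\alpha$ with $u\in\mathcal A$. In particular, $|P|\le|\mathcal A|$. By computing and comparing centers, we can test whether a dart at a given address belongs to the pointer's cluster. By counting, we can find the rank of a dart in $P$ and an address of the $j$th smallest dart of $P$. A vertex lies in $\partial P$ exactly if some dart of $P$ at that vertex has its $\sigma$-successor outside $P$.

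The *code* of $P$ lists its darts by rank and records which of them share a vertex and which lie at the boundary. It has $D^{O(1)}$ bits, is the same from every dart of $P$, and each of its bits can be obtained as just described. Choose $N$ large enough to hold it.

Each bit of $\mathrm{red}(P)$ is a function of the code that is computable in the scratch area; on invalid codes we let it be $0$. By Lemma 3.4 we can read these bits, and likewise any bit computable from the code in space $D^{O(1)}$.

*The new graph.* The $j$th edge of $\mathrm{red}(P)$ takes the name of the $j$th smallest edge of $P$. A vertex of $\mathrm{red}(P)$ outside the boundary is named by the number of the step together with its least dart, and its darts are ordered increasingly.

A boundary vertex $v$ keeps its name. In its cyclic order, the least dart of each cluster $P$ at $v$ is replaced by the block of darts that $\mathrm{red}(P)$ has at $v$, in increasing order. All other old darts at $v$ are dropped. The blocks are nonempty because pieces have no isolated vertices.

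The new $\mathsf{Alive}$ calls the old one and, on a positive answer, compares the rank of the edge with $|\mathrm{red}(P)|$. The new $\mathsf{Name}$ visits a suitable dart of the cluster, reads a bit of the pointer or of the step number or calls the old $\mathsf{Name}$, and returns.

The new $\mathsf{Next}$ moves within the cluster unless the pointer is at the last dart of a block at a boundary vertex $v$. In that case it proceeds as follows:

1. It moves to the least dart of $P$ at $v$.
2. It calls the old $\mathsf{Next}$, at least once, until it reaches a dart that is the least of its own cluster at $v$.
3. It moves to the first dart of that cluster's block.

The loop terminates because the order is cyclic, and it needs no counter. $\mathsf{Prev}$ is symmetric. All procedures change $\rho$ only through Lemma 3.4 and the old procedures, so they are tidy. ∎

**Claim of Theorem 2.2.** *Membership in a compressible family is in para-L.*

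*Proof.* Let $G_0$ be the input, with the darts at each vertex in increasing order. It is accessible with cost $O(\log\log n)$, since its procedures can read the input using the scratch area.

Let $L=2\lceil3\log n/\log W\rceil=O(\log n/\log\log n)$. Define $G_1,\dots,G_L$ by alternating walk steps and twin steps. The advice consists of one list $\Omega$, which has $2MT\le\log n$ bits, and $O(\log\log n)$ further bits for each step. Its length is $O(\log n)$. By Lemma 3.5, every $G_i$ is accessible with cost $O(L\log\log n)=O(\log n)$. The other storage areas also have $O(\log n)$ bits.

The machine tries all advice strings. For each, it counts the darts of $G_L$ using $\mathsf{Alive}$. If $|G_L|\le a$, it writes down a copy of $G_L$ in $O_k(1)$ bits. To do so, it locates darts by their rank, scanning anew each time, and compares vertex names bit by bit. It accepts if some such copy lies in $\Pi_k$.

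By (∗), the machine accepts only if $G_0\in\Pi_k$. Conversely, let $G_0\in\Pi_k$. Then all $G_i$ lie in $\Pi_k$. Take $\Omega$ from Lemma 3.2 and choose the rest of the advice step by step according to Lemmas 3.2 and 3.3. Each pair of steps divides the number of edges by at least $W^{1/3}$ or brings it to at most $a$. Hence $|G_L|\le a$, and the machine accepts. ∎

**Claim of Theorem 4.2.** *MSO model checking, parameterized by tree-width and formula, is in para-L.*

*Proof.* View a graph as an incidence structure. Write $P\equiv_rQ$ if the pieces satisfy the same MSO sentences of quantifier rank at most $r$, with constants for the boundary vertices. We use these standard facts [17]:

- Replacing a piece by an $\equiv_r$-equivalent one preserves the rank-$r$ type of the whole structure. This also holds with constants outside the piece or on its boundary, and with unary predicates.
- The relation $\equiv_r$ can be decided through the Ehrenfeucht–Fraïssé game in space $r^{O(1)}+(|P|+|Q|)^{O(1)}$.
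- Given $w$, satisfiability of MSO sentences over graphs of tree-width at most $w$ is decidable.

Moreover, "tree-width at most $w$" is expressed by a sentence computable from $w$, because the excluded minors are computable [26].

Let $\Pi_{w,\psi}$ be the class of connected graphs of tree-width at most $w$ that satisfy $\psi$. It is defined by a sentence of some computable rank $r$. We show that this family is compressible. Its members exclude $K_{w+2}$. Let $\mathrm{red}(P)$ be the first piece with the fewest edges such that $\mathrm{red}(P)\equiv_rP$. Exhaustive search finds it within the permitted space.

For the size bound, let $P$ have tree-width at most $w$ and $b$ boundary vertices. Take a rooted binary tree decomposition of width at most $w$, and assign each edge to a bag containing its ends. Select the root and, for each boundary vertex, one node containing it. Close this selection under least common ancestors.

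At most $2(b+1)$ nodes are selected. The other nodes form at most $4(b+1)$ subtrees, each adjacent to at most two selected nodes. This splits the edges of $P$ into at most $6(b+1)$ sets. The vertices that one set shares with the others or with $\partial P$ lie in at most two bags.

There are finitely many rank-$r$ types of pieces with at most $2w+2$ boundary vertices. We can decide which of them occur at tree-width at most $w$ and find a representative of each. Replacing every set by its representative gives a piece that is $\equiv_r$-equivalent to $P$ and has $O_k(b+1)$ edges. So the family is compressible.

Now let $(G,w,\varphi)$ be an instance, and ignore labels that $\varphi$ does not mention. Subdivide every edge once. Attach to every vertex a number of loops, at least two, that encodes its labels and whether it stands for a vertex or an edge. Add a new vertex with exactly one loop, adjacent to all others.

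The resulting graph $G^*$ is connected and computable in para-L. It has tree-width at most $w+2$ if $G$ has tree-width at most $w$. Translate "$\varphi$ holds and the tree-width is at most $w$" into a sentence $\psi$ about $G^*$. The instance is positive exactly if $G^*\in\Pi_{w+2,\psi}$, and Theorem 2.2 applies. ∎

**Claim of Theorem 4.3.** *Sets satisfying an MSO formula can be computed in para-L.*

*Proof.* Encode the input as in the previous proof and run the algorithm for $\exists U_1\cdots\exists U_j\,\varphi$. Choose $r$ so that $r-j$ is at least the rank of the translated formula $\varphi$. Fix the first accepting advice, and store a solution for $G_L$ in $O_k(1)$ bits.

Given a solution for $G_{i+1}$, we define one for $G_i$ cluster by cluster. Since $P\equiv_r\mathrm{red}(P)$, the restriction of the solution to $\mathrm{red}(P)$ is matched by sets in $P$ for which the two expanded pieces are $\equiv_{r-j}$-equivalent. Choose the first such sets. They agree with the given solution on $\partial P$, so the choices for different clusters are consistent. By the replacement property, they form a solution for $G_i$.

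Let $\mathsf{Sol}_i$ report which sets contain the edge and the vertex at the pointer. For $i<L$, its answer is determined by the code of the cluster, the rank of the dart, and the answers of $\mathsf{Sol}_{i+1}$ on the darts of $\mathrm{red}(P)$. These darts have names in $P$, so we can reach them by addresses. The answer is computable from these data in space $D^{O(1)}$, and Lemma 3.4 applies.

The procedure $\mathsf{Sol}_L$ saves the pointer, finds its rank among the darts of $G_L$ by scanning, restores it, and looks up the answer. At most one call of $\mathsf{Sol}_L$ is active at any time.

The stack always consists of frames for $\mathsf{Sol}_0,\dots,\mathsf{Sol}_i$ followed by one access to $G_i$, for some $i$. This is $O(\log n)$ bits. Calling $\mathsf{Sol}_0$ on every dart outputs the solution. ∎

**Claim of Theorem 4.4.** *Tree decompositions of width at most $w$ can be computed in para-L.*

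*Proof.* Test the tree-width by Theorem 4.2. By [11], for every $w$ there is an MSO transduction that produces, for every graph of tree-width at most $w$, a tree decomposition of width at most $w$. This means that there are a number $\ell$, set variables $\bar U$, and finitely many MSO formulas with the following property. Each formula has the free variables $\bar U$ and at most two free element variables. For some value of $\bar U$, the formulas define the nodes, the parent relation, and the bags of such a decomposition, with nodes taken from $\ell$ copies of $V(G)\cup E(G)$.

That a value of $\bar U$ has this property is expressed by an MSO formula $\chi(\bar U)$. It is decidable whether $\exists\bar U\chi$ holds in all graphs of tree-width at most $w$. So suitable formulas can be computed from $w$ by enumeration.

Compute $\bar U$ by Theorem 4.3. Then evaluate the defining formulas on all elements and pairs by Theorem 4.2, passing $\bar U$ and the elements as labels. This composes two para-L computations. ∎

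**Claim of Theorem 4.7.** *Minor testing is in para-L.*

*Proof.* Assume $H$ is nonempty. Adding a universal vertex to both $G$ and $H$ preserves the answer. Indeed, from a model in the enlarged graph we can discard one branch set so that the others avoid the new vertex, and they still contain a model of $H$.

After doing this three times, both graphs are connected and $H$ has minimum degree at least 3. Put $q=|V(H)|\ge4$. Subdividing edges of a host graph does not affect whether it has $H$ or $K_q$ as a minor. We show that the classes $\Pi_H$ of connected $H$-minor-free graphs form a compressible family. Their members exclude $K_q$.

Call a piece *proper* if it is $H$-minor-free and each of its components meets the boundary. Call proper pieces $P$ and $Q$ with the same boundary *similar* if two conditions hold:

- Their components induce the same partition of the boundary.
- For every context $F$, the graph $F\cup P$ has $H$ as a minor exactly if $F\cup Q$ does.

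Similar pieces are $\Pi_H$-equivalent.

We claim that every proper piece $P$ with $b$ boundary vertices is similar to one with at most $\kappa b$ edges, where $\kappa$ is computable from $H$. Subdivide every edge of $P$ twice. The result is simple and has no edges within the boundary. Let $R$ have the fewest vertices in its $q^2$-equivalence class.

Every context becomes compatible when we subdivide its edges twice and add the missing boundary vertices. So $P$ and $R$ behave alike in all contexts with respect to both $H$ and $K_q$. The empty context shows that $R$ is $H$-minor-free, and hence $K_q$-minor-free. By Facts 4.6 and 2.3, $R$ has at most $d\cdot g(q,q^2)\cdot b$ edges.

For boundary vertices $u\ne v$, use $K_q$ minus the edge $uv$ as a context. Its union with a $K_q$-minor-free piece has a $K_q$ minor exactly if $u$ and $v$ are connected in the piece. For if they are not, every block of the union lies in the piece or in the context. Thus $P$ and $R$ induce the same partition of the boundary. Delete the components of $R$ that avoid the boundary, and add a loop at every boundary vertex. This proves the claim.

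To test similarity, contexts with at most $\kappa b$ edges suffice. A context that distinguishes two proper pieces is itself $H$-minor-free. We can make it a proper piece by deleting components and adding loops, and then shrink it by the claim. So similarity is decidable in space $O_k(1)+(|P|+|Q|)^{O(1)}$.

Define $\mathrm{red}(P)$ as follows:

- If $P$ is proper, it is the first similar piece with the fewest edges.
- If $\partial P=\emptyset$ and $P\in\Pi_H$, it is a single loop.
- Otherwise, it is $P$.

A piece of a member of $\Pi_H$ is either proper or the whole graph. So Definition 2.1 is satisfied, and Theorem 2.2 applies. ∎

**Claim of Corollary 4.8.** *The listed problems are in para-L.*

*Proof.* A graph with a feedback vertex set of size at most $k$ has tree-width at most $k+1$, and the property is MSO-definable. So item 1 follows from Theorem 4.2.

For $k\ge3$, item 2 asks for a $C_k$ minor. The classes in item 3 are minor-closed, and their excluded minors are computable from the parameter [26, 28, 1]. We test these minors one after another by Theorem 4.7.

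For item 4, let the pairs $(s_i,t_i)$ consist of $2k$ distinct terminals, and put $p=q+2k$. For each $i$, add a *gadget*: a copy of $K_p$ minus the edge $s_it_i$, whose other $p-2$ vertices are new. We claim that the paths exist exactly if the new graph has the disjoint union of $k$ copies of $K_p$ as a minor. If the paths exist, they supply the missing edges.

Conversely, consider a model of $K_p$. At least $q$ of its branch sets avoid the terminals. They are pairwise adjacent and cannot all lie in the $K_q$-minor-free input graph, so they lie among the new vertices of one gadget $i$. Every branch set then meets this gadget, and hence contains exactly one of its $p$ vertices. The branch sets of $s_i$ and $t_i$ are adjacent, so their union contains an $s_i$–$t_i$ path that avoids the other vertices of the gadget.

The $k$ disjoint models use distinct gadgets and together cover all gadget vertices. The resulting paths are therefore disjoint and lie in the input graph. ∎
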